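\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cc}{\mathbf c}
\newcommand{\tup}{\mathbf p}
\newcommand{\lb}{\mathbf l}
\newcommand{\one}{\mathbf 1}
\newcommand{\bl}{\operatorname{BL}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\title{Brascamp-Lieb constants of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
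We prove a Brascamp-Lieb (BL) inequality for arbitrary polynomial maps over an arbitrary field. If $\dim Z\le\sum_jp_j\dim\pi_j(Z)$ for all irreducible subvarieties $Z$ of $X$, then $|E|\le C\prod_j|\pi_j(E)|^{p_j}$ for all finite $E\subseteq X$, where $C$ depends only on dimensions and degrees. This proves a conjecture of Slavov. Over a finite field $\FF_q$, we determine the BL constant of every algebraic datum, at every tuple of exponents, up to a bounded factor. It is a power of $q$, attained up to such a factor on a subvariety of bounded degree. In particular, we obtain the order of magnitude of all $L^r\to L^s$ norms of the averaging operator over any variety, endpoints included. The main theorem allows several independent sources, as in the setting of bipartite quivers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a field $\FF$ with algebraic closure $\KK$. An \emph{algebraic datum} $\pi$ over $\FF$ consists of Zariski closed sets $X_i\subseteq\KK^{d_i}$, $i\in[k]$, and polynomial maps
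$$
\pi_j:\KK^{d_1}\times\cdots\times\KK^{d_k}\to\KK^{n_j},\qquad j\in[m],
$$
all given by polynomials with coefficients in $\FF$. We assume that each $X_i(\FF)$ is non-empty. The datum has \emph{complexity at most $M$} if $\sum_id_i$, $\sum_jn_j$, and the degrees of these polynomials are at most $M$.

Given weights $\cc\in[0,1]^k$ and $\tup\in[0,1]^m$, the \emph{BL constant} of the datum is defined by
\begin{equation}\label{eq:BL}
\log\bl_\FF(\pi,\cc,\tup)=\sup\left\{\sum_{i=1}^kc_iH(\xi_i)-\sum_{j=1}^mp_jH\big(\pi_j(\xi_1,\ldots,\xi_k)\big)\right\}.
\end{equation}
Here $H$ is Shannon entropy, and the supremum is over independent random points $\xi_i\in X_i(\FF)$ taking finitely many values. For linear data, this is the counting measure version of the Anantharam-Jog-Nair constant \cite{AJN}, which is a BL constant of a bipartite quiver in the sense of Chindris and Derksen \cite{CD}. When $k=1$ and $c_1=1$, it is the best constant in the inequality
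\begin{equation}\label{eq:functional}
\sum_{x\in X(\FF)}\ \prod_{j=1}^mf_j(\pi_j(x))^{p_j}\le\bl\cdot\prod_{j=1}^m\Big(\sum_{y\in\FF^{n_j}}f_j(y)\Big)^{p_j},\qquad f_j\ge0.
\end{equation}

Call a subvariety \emph{invariant} if it is stable under $\operatorname{Aut}(\KK/\FF)$. For perfect $\FF$, this means that it is defined over $\FF$. Call $Z=Z_1\times\cdots\times Z_k$ \emph{admissible} if each $Z_i\subseteq X_i$ is invariant and irreducible over $\KK$, and set
\begin{equation}\label{eq:alpha}
\delta(Z)=\sum_{i=1}^kc_i\dim Z_i-\sum_{j=1}^mp_j\dim\pi_j(Z),\qquad \alpha=\max_{Z\text{ admissible}}\delta(Z).
\end{equation}
Rational points are admissible, so $\alpha\ge0$.

For linear maps, BL constants are governed by algebra. Their finiteness is decided by dimension inequalities for subspaces, both for Lebesgue measure \cite{BCCT} and for counting measure \cite{BCCT2,CDKSY}. Moreover, Chindris and Derksen \cite{CD} proved that for rational exponents the Euclidean constant is a semi-algebraic function of the maps. Nonlinear inequalities are often deduced from hypotheses on the differentials. This is the case for the local inequality of \cite{BBBCF}, for the inequalities that follow from the joints theorem for varieties \cite{TYZ}, and for Johnsrude's inequality on residue classes in $\ZZ^n$ \cite{Joh}. Such hypotheses do not detect curvature. For Radon-like transforms, where curvature is the whole issue, Christ \cite{Chr} suggested that there should be almost extremal sets of bounded algebraic complexity. Over finite fields, Carbery, Stones and Wright \cite{CSW} raised the problem of finding the $L^r\to L^s$ bounds for averages over a variety. It has been solved for particular classes of varieties by estimating exponential sums; see \cite{CSW,KS}. Recently, Slavov \cite[Conjectures 8 and 39]{Sla} conjectured a BL inequality for varieties over any field, with subvarieties in place of subspaces.

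Our main result proves this conjecture. It also determines the constant over finite fields, whether or not the dimension inequalities hold.

\begin{theorem}\label{thm:main}
For every $M$ there is a constant $C$ such that the following statements hold for every field $\FF$, every algebraic datum over $\FF$ of complexity at most $M$, and all weights $\cc,\tup$.
\begin{enumerate}
\item Let $\xi_i\in X_i(\FF)$ be independent random points whose coordinates all lie in a fixed set with $q$ elements. Then
$$
\sum_{i=1}^kc_iH(\xi_i)\le\sum_{j=1}^mp_jH\big(\pi_j(\xi_1,\ldots,\xi_k)\big)+\alpha\log q+\log C.
$$
In particular, $\bl_\FF(\pi,\cc,\tup)\le C$ whenever $\alpha=0$.
\smallskip
\item If $\FF=\FF_q$, then
$$
C^{-1}q^\alpha\le\bl_{\FF_q}(\pi,\cc,\tup)\le Cq^\alpha.
$$
\item If $\FF$ is algebraically closed, or finite with at least $C$ elements, then the maximum in \eqref{eq:alpha} is attained by some $Z$ with $\deg Z_i\le C$ for all $i$.
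\end{enumerate}
\end{theorem}

There is no assumption of smoothness, separability or scaling, and there is no logarithmic loss. The first consequence is Slavov's conjecture, in the form that is uniform over all fields.

\begin{corollary}\label{coro:slavov}
Let $X,\pi_1,\ldots,\pi_m$ be a datum with $k=1$ and complexity at most $M$, and let $\tup\in(0,1]^m$. Suppose that
$$
\dim Z\le\sum_{j=1}^mp_j\dim\pi_j(Z)\qquad\text{for every irreducible subvariety }Z\subseteq X.
$$
Then \eqref{eq:functional} holds with a constant $C$ depending only on $M$. In particular, $|E|\le C\prod_j|\pi_j(E)|^{p_j}$ for every finite set $E\subseteq X(\FF)$.
\end{corollary}

The second consequence concerns the averaging problem. We give $\FF_q^n$ the uniform probability measure, and write $\asymp$ for equality up to a factor bounded in terms of the complexity.

\begin{corollary}\label{coro:averages}
Let $V\subseteq\KK^n$ be a geometrically irreducible variety over $\FF_q$ with a rational point, and let $A_Vf(y)=|V(\FF_q)|^{-1}\sum_{v\in V(\FF_q)}f(y-v)$. Let $X=\{(x,y)\mid y-x\in V\}$, with its two projections $\pi_1,\pi_2$ to $\KK^n$. Then, for all $1\le r,s\le\infty$,
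$$
\|A_V\|_{L^r\to L^s}\asymp q^\beta,\qquad\beta=\max_Z\Big\{\tfrac1r\codim\pi_1(Z)+\big(1-\tfrac1s\big)\codim\pi_2(Z)-\codim_XZ\Big\},
$$
where $Z$ runs over the geometrically irreducible subvarieties of $X$ defined over $\FF_q$.
\end{corollary}

Thus the bounds that are uniform in $q$ are those in the closed rational polygon $\beta=0$ of the $(1/r,1/s)$-plane.

The proof of Theorem \ref{thm:main} has two stages. In Section \ref{sec:model} we attach to any random point $\xi\in\KK^n$ scales $r_1\le\cdots\le r_n$ and random subvarieties $Z_0,\ldots,Z_n$ through $\xi$. The entropy of $\xi$ is the expectation of $\sum_l\log(1/r_l)$, up to a constant. A polynomial of degree $N$ that vanishes at $\xi$ to order much more than $r_lN$ tends to vanish on $Z_l$ (Theorem \ref{thm:model}). In Section \ref{sec:proof} we compare the scales of $\xi$ with those of its images. This gives an upper bound in which subvarieties of large degree enter only at fine scales (Theorem \ref{thm:upper}). Testing that bound on an optimal subvariety yields the degree bound, and then the lower bound.

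Several ideas in Section \ref{sec:model} come from earlier work. Shifting the vanishing orders point by point is the handicap method of Yu and Zhao \cite{YZ}, developed further in \cite{TYZ}. Differentiating along base loci and counting initial forms goes back to work on Seshadri constants \cite{EKL,Nak}. Our scales are a weighted, many-point version of the successive minima of Ambro and Ito \cite{AI}, and they play a role similar to that of Walsh's partial degrees \cite{Wal}.

Corollary \ref{coro:slavov} can apply even when the linearized inequality fails at every point (see Example \ref{ex:contact}). Over an infinite field the condition $\alpha=0$ is not always necessary for finiteness, since $X(\FF)$ may be small. It is necessary over the algebraic closure of a finite field, by Theorem \ref{thm:main}(2).

\medskip
\noindent\textbf{Terminology.} Varieties are closed subsets of affine spaces over $\KK$, and the degree of a variety is that of its projective closure. Random variables take finitely many values. We write $\mult_yP$ for the order of vanishing of a polynomial $P$ at $y$, and put $\mult_WP=\min_{y\in W}\mult_yP$. For $P\ne0$, we set
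$$
\mu_y(P)=\frac{\mult_yP}{\deg P},
$$
with $\mu_y(P)=0$ if $P$ is constant. The Hasse derivatives of $P$ are defined by $P(y+z)=\sum_\beta(\partial^\beta P)(y)z^\beta$. They satisfy $\mult_y\partial^\beta P\ge\mult_yP-|\beta|$ in every characteristic. We say that $P$ \emph{cuts} an irreducible variety $W$ if it does not vanish identically on $W$. The common zero set of a space $V$ of polynomials is denoted by $\Bs(V)$.

\section{Computing entropy along random subvarieties}\label{sec:model}

Throughout this section, $\xi$ is a random point of $\FF^n$, with law $\nu$ and finite support $\Omega$.

\subsection{The scales of a random point}
We begin by constructing the polynomials that will be used to cut subvarieties.

\begin{prop}\label{prop:scales}
There are functions $0<r_1\le\cdots\le r_n\le1$ on $\Omega$ with the following properties.
\begin{enumerate}[(a)]
\item $r_1(y)\cdots r_n(y)\ge\nu(y)/(2\,n!)$ for every $y\in\Omega$.
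\item Every irreducible variety $W\subseteq\KK^n$ of dimension $l\ge1$ is cut by a polynomial $P_W$ such that $\mu_y(P_W)\ge r_l(y)$ for all $y\in\Omega\cap W$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be a large integer and put $T=\binom{N+n}{n}$. For $h:\Omega\to\ZZ$ and $s\in\ZZ$, consider
$$
V_s^h=\{P\in\KK[z_1,\ldots,z_n]\mid\deg P\le N,\ \mult_yP\ge s-h(y)\text{ for all }y\in\Omega\}.
$$
These spaces decrease with $s$. They have dimension $T$ for $s\le\min h$ and are zero for $s>N+\min h$. In any system of affine coordinates,
\begin{equation}\label{eq:derivative}
\partial^\beta V_s^h\subseteq V^h_{s-|\beta|}.
\end{equation}

\medskip
\noindent\textbf{Step 1: the choice of $h$.} Put
$$
\Phi(h)=\sum_ss\cdot\dim(V_s^h/V_{s+1}^h),\qquad\Psi(h)=\Phi(h)-T\sum_y\nu(y)h(y).
$$
Adding a constant to $h$ does not change $\Psi$. If $\min h=0$, then $\Psi(h)\le T(N-\sum_y\nu(y)h(y))$, so only finitely many such $h$ have $\Psi(h)\ge0$. Since $\Psi(0)\ge0$, the function $\Psi$ attains its maximum. Fix a maximizer $h$ and write $V_s=V_s^h$.

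For $y\in\Omega$, let $L_s(y)$ be the space of homogeneous parts of degree $s-h(y)$ in the Taylor expansions at $y$ of the elements of $V_s$. It is zero if $s<h(y)$. The kernel of $V_s\to L_s(y)$ is $V_s^{h-\one_y}$. Summation by parts and the inequality $\Psi(h)\ge\Psi(h-\one_y)$ give
\begin{equation}\label{eq:balance}
\sum_s\dim L_s(y)=\Phi(h)-\Phi(h-\one_y)\ge T\nu(y).
\end{equation}

\medskip
\noindent\textbf{Step 2: counting initial forms.} Fix $y\in\Omega$. For $l\in[n]$, let $s_l(y)$ be the largest $s$ such that $\Bs(V_s)$ contains no irreducible variety of dimension $l$ through $y$. Put $b_l=s_l(y)-h(y)$. Then $b_1\le\cdots\le b_n$, and $b_n\le N$ because $V_{s_n(y)}\ne0$.

For each $l$, choose an irreducible variety $W_l\subseteq\Bs(V_{s_l(y)+1})$ of dimension $l$ through $y$. Its tangent cone at $y$ has dimension $l$. We can therefore choose successively a basis $v_1,\ldots,v_n$ of $\KK^n$ with $v_l$ in the tangent cone of $W_l$. Let $z_1,\ldots,z_n$ be the corresponding coordinates centered at $y$.

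We claim that every monomial $z^a$ occurring in an element of some $L_s(y)$ satisfies $a_l\le b_l$ for all $l$. Suppose instead that $z^a$ occurs in $P\in V_s$, where $|a|=s-h(y)$ and $a_l>b_l$. Let $\beta$ be obtained from $a$ by replacing $a_l$ with $0$. Then $|\beta|\le s-s_l(y)-1$, so $\partial^\beta P$ vanishes on $W_l$ by \eqref{eq:derivative}. On the other hand, $\partial^\beta P$ has order at least $a_l$ at $y$, and its coefficient of $z_l^{a_l}$ is the coefficient of $z^a$ in $P$. Its initial form is therefore non-zero at $v_l$. This contradicts the choice of $v_l$ and proves the claim.

The spaces $L_s(y)$ lie in different degrees. Hence the claim and \eqref{eq:balance} show that all $b_l\ge0$ and
$$
\prod_{l=1}^n(b_l+1)\ge T\nu(y)\ge\frac{\nu(y)(N+1)^n}{n!}.
$$
In particular $b_1+1\ge\nu(y)(N+1)/n!$. If $N$ is large enough in terms of $\nu$ and $n$, then $b_1\ge1$ and $\prod_lb_l\ge\frac12\prod_l(b_l+1)$ at every $y\in\Omega$. So (a) holds with $r_l(y)=b_l/N$.

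\medskip
\noindent\textbf{Step 3: the polynomials $P_W$.} Given $W$ of dimension $l\ge1$, let $s(W)$ be the largest $s$ with $W\not\subseteq\Bs(V_s)$, and choose $P_W\in V_{s(W)}$ cutting $W$. If $y\in\Omega\cap W$, then $s(W)\ge s_l(y)$. Thus
\begin{equation}\label{eq:PW}
\mu_y(P_W)\ge\frac{s(W)-h(y)}N\ge r_l(y),
\end{equation}
which proves (b).
\end{proof}

We call $r_1,\ldots,r_n$ the \emph{scales} of $\xi$, and put $r_0=0$. We keep the notation of this proof for the rest of the section.

\subsection{Random subvarieties}
By an \emph{$l$-cycle} we mean a finite sum $\Gamma=\sum_Wa_W[W]$ of irreducible varieties of dimension $l$, with real coefficients $a_W\ge0$. The degree, and the Samuel multiplicity $\mult_y$ at a point, extend linearly to cycles. If $Q$ cuts $W$ and $\dim W\ge1$, then
\begin{equation}\label{eq:bezout}
\deg\operatorname{div}(Q|_W)\le\deg Q\cdot\deg W,\qquad\mult_y\operatorname{div}(Q|_W)\ge\mult_yQ\cdot\mult_yW.
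\end{equation}
The first inequality is B\'ezout's theorem. For the second, see \cite[Theorems 14.7 and 14.9]{Mat}.

A \emph{cutting rule} $Q$ assigns to each irreducible variety $W$ under consideration a polynomial $Q_W$ that cuts $W$. For an $l$-cycle $\Gamma$ with $l\ge1$, put
$$
\Gamma\cdot Q=\sum_W\frac{a_W}{\deg Q_W}\operatorname{div}(Q_W|_W),
$$
omitting the terms in which $Q_W$ is constant. By \eqref{eq:bezout},
\begin{equation}\label{eq:cut}
\deg(\Gamma\cdot Q)\le\deg\Gamma,\qquad\mult_y(\Gamma\cdot Q)\ge\sum_Wa_W\mult_y(W)\,\mu_y(Q_W).
\end{equation}
For the rule $P=(P_W)$ of Proposition \ref{prop:scales}, this gives $\mult_y(\Gamma\cdot P)\ge r_l(y)\mult_y\Gamma$ for all $y\in\Omega$.

\begin{lemma}\label{lemma:cycles}
Every $l$-cycle $\Gamma$ satisfies
\begin{equation}\label{eq:cycles}
\sum_{y\in\Omega}r_1(y)\cdots r_l(y)\mult_y\Gamma\le\deg\Gamma.
\end{equation}
Moreover,
\begin{equation}\label{eq:entropy}
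H(\xi)\le\EE\sum_{l=1}^n\log\frac1{r_l(\xi)}\le H(\xi)+\log(2\,n!).
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:cycles} is clear for $l=0$. For $l\ge1$ it follows by induction, applied to $\Gamma\cdot P$. Taking $\Gamma=[\KK^n]$ gives $\sum_y\prod_lr_l(y)\le1$. By Jensen's inequality, $\EE\log\big(\prod_lr_l(\xi)/\nu(\xi)\big)\le0$, which is the first half of \eqref{eq:entropy}. The second half follows from Proposition \ref{prop:scales}(a).
\end{proof}

Define cycles by $\Gamma_n=[\KK^n]$ and $\Gamma_{l-1}=\Gamma_l\cdot P$. They satisfy
\begin{equation}\label{eq:Gamma}
\deg\Gamma_l\le1,\qquad\mult_y\Gamma_l\ge r_{l+1}(y)\cdots r_n(y)>0\qquad\text{for all }y\in\Omega.
\end{equation}
Write $\Gamma_l=\sum_Wa_W[W]$. Given $\xi=y$, choose a component $Z_l$ of $\Gamma_l$ at random, with
$$
\Pr(Z_l=W\mid\xi=y)=\frac{a_W\mult_yW}{\mult_y\Gamma_l},
$$
independently for different $l$. Thus $Z_l$ is an irreducible variety of dimension $l$ through $\xi$, with $Z_0=\{\xi\}$ and $Z_n=\KK^n$. The next result says that no cutting rule does much better than $P$ on these varieties.

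\begin{theorem}\label{thm:model}
For every $l\in[n]$ and every cutting rule $Q$,
$$
\EE\,\frac{\mu_\xi(Q_{Z_l})}{r_l(\xi)}\le2\,n!.
$$
\end{theorem}

\begin{proof}
By Proposition \ref{prop:scales}(a) and \eqref{eq:Gamma},
$$
\frac{\nu(y)}{r_l(y)\mult_y\Gamma_l}\le2\,n!\;r_1(y)\cdots r_{l-1}(y).
$$
Using \eqref{eq:cut} and then \eqref{eq:cycles}, we see that the expectation is at most
\[
2\,n!\sum_{y\in\Omega}r_1(y)\cdots r_{l-1}(y)\mult_y(\Gamma_l\cdot Q)\le2\,n!\,\deg(\Gamma_l\cdot Q)\le2\,n!.\qedhere
\]
\end{proof}

\subsection{Degrees and fields of definition}
We now show that $Z_l$ is invariant, and has controlled degree, when there is a gap between $r_l$ and $r_{l+1}$. This is what makes the bound over finite fields sharp. We use three known results, all valid in every characteristic.
\begin{enumerate}[(F1)]
\item Let $I$ be a radical ideal in a polynomial ring over $\KK$, whose minimal primes have height at most $n$. A polynomial vanishing to order at least $nt$ on a dense open subset of the zero set of $I$ belongs to $I^t$. This is the containment $I^{(nt)}\subseteq I^t$ of \cite{ELS,HH}, combined with the Zariski-Nagata description of symbolic powers.
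\item The restrictions of the polynomials of degree at most $e$ to an irreducible variety $W$ of dimension $l$ span a space of dimension at most $\deg W\cdot\binom{e+l}l$ \cite{Cha}.
\item Let $x$ be an isolated common zero of $P_1,\ldots,P_c\in\KK[z_1,\ldots,z_c]$, with local algebra $A_x$. Write $P_i(z)-P_i(z')=\sum_jP_{ij}(z,z')(z_j-z_j')$, and let $B=\det(P_{ij})$ be the B\'ezoutian. Then $\lambda\mapsto(\mathrm{id}\otimes\lambda)(B)$ is an isomorphism $\operatorname{Hom}_\KK(A_x,\KK)\to A_x$ \cite{SS}.
\end{enumerate}

The following lemma is of the same kind as the interpolation estimates of Chardin and Philippon \cite{CP}.

\begin{lemma}\label{lemma:separate}
Let $Y\subseteq\KK^n$ be defined by polynomials of degree at most $D$. Let $W\ne W'$ be irreducible components of $Y$ of the same degree and the same dimension $l\ge1$. Then some polynomial of degree at most $2n^2D$ vanishes on $W'$ and cuts $W$.
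\end{lemma}

\begin{proof}
Put $c=n-l$ and $U=W\cup W'$. A general affine subspace $\Lambda$ of dimension $c$ meets $U$ transversally in a set $S$ of $2\deg W$ smooth points of $U$, none of which lies on another component of $Y$. Choose coordinates in which $\Lambda=\{z_1=\cdots=z_l=0\}$. The points of $S$ are isolated common zeros of $c$ general linear combinations of the equations of $Y$, restricted to $\Lambda$. Let $B$ be the B\'ezoutian of these $c$ polynomials.

For $x\in S$, use (F3) to choose $\lambda$ with $(\mathrm{id}\otimes\lambda)(B)=1$ in $A_x$. The polynomial $a_x(z)=\lambda(B(z,\cdot))$ has degree at most $cD$, and $a_x(x)=1$. Let $x'\in S$ be another point. By Cramer's rule, $B(x',z')(x_j'-z_j')=0$ in $A_x$ for every coordinate $j$ on $\Lambda$. Some $x_j'-z_j'$ is a unit of $A_x$, so $a_x(x')=0$.

Regard the $a_x$ as polynomials on $\KK^n$, and consider $\sum_xg_x(z_1,\ldots,z_l)a_x$, where the polynomials $g_x$ are not all zero. Choose $x$ so that $g_x$ has the least order at the origin. Since $z_1,\ldots,z_l$ are local parameters of $U$ at $x$, the sum has exactly this order on $U$ at $x$. In particular it is non-zero on $U$.

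Take $b=2lcD$. It follows that the polynomials of degree at most $b+cD$ span a space of dimension at least $2\deg W\cdot\binom{b+l}l$ on $U$. By (F2), the dimension of their span on $W'$ is at most
$$
\deg W\cdot\binom{b+cD+l}l\le\deg W\cdot\binom{b+l}l\Big(1+\frac1{2l}\Big)^l<2\deg W\cdot\binom{b+l}l.
$$
So one of them vanishes on $W'$ but not on $U$. Finally, $b+cD\le2n^2D$.
\end{proof}

\begin{prop}\label{prop:gap}
There is a random variable $\Theta\ge0$, with expectation bounded in terms of $n$, such that the following holds for $1\le l<n$. If $r_{l+1}(\xi)>\Theta\,r_l(\xi)$, then $Z_l$ is invariant and
$$
\deg Z_l\le\big(4n/r_{l+1}(\xi)\big)^n.
$$
\end{prop}

\begin{proof}
Let $G=\operatorname{Aut}(\KK/\FF)$, and let $W$ be irreducible of dimension $l$. Let $D(W)$ be the least $D\ge1$ such that $W$ is an irreducible component of the zero set of a $G$-stable set of polynomials of degree at most $D$. Put $D(W)=\infty$ if there is no such $D$. B\'ezout's theorem gives $\deg W\le D(W)^n$. We claim that
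\begin{equation}\label{eq:gap}
r_{l+1}(y)\le\frac{2n}{D(W)}+n\,r_l(y)+\mu_y(P_W)\qquad\text{for all }y\in\Omega\cap W.
\end{equation}

Let $s^+$ be the largest $s$ such that no irreducible subvariety of $\Bs(V_s)$ of dimension $l+1$ contains $W$. Put $u=s^+-s(W)\ge0$. Since $s_{l+1}(y)\le s^+$, inequality \eqref{eq:PW} gives
$$
r_{l+1}(y)\le u/N+\mu_y(P_W).
$$
If $u<n$, this implies \eqref{eq:gap}, because $r_l(y)\ge1/N$.

Suppose that $u\ge n$. Then $W$ is a component of $\Bs(V_{s^+})$. By \eqref{eq:derivative}, the derivatives of order less than $u$ of an element of $V_{s^+}$ lie in $V_{s(W)+1}$, and so vanish on $W$. Thus $V_{s^+}$ vanishes to order at least $u$ along $W$. Since $\Omega\subseteq\FF^n$, the space $V_{s^+}$ is $G$-stable. Hence $W$ has finitely many conjugates, and $V_{s^+}$ vanishes to order at least $u$ along each.

Let $I$ be the homogeneous ideal of the projective closure of the union of these conjugates, and let $t=\lfloor u/n\rfloor\ge u/(2n)$. By (F1), the homogenization of an element of $V_{s^+}$ lies in $I^t$. It has degree at most $N$, so it lies in the ideal generated by the elements of $I$ of degree at most $N/t$. The affine zero set of these elements therefore contains $W$ and is contained in $\Bs(V_{s^+})$. It has $W$ as a component, so $D(W)\le N/t\le2nN/u$. This proves \eqref{eq:gap}.

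Next, suppose that $W$ is not invariant and $D(W)<\infty$. Apply Lemma \ref{lemma:separate} to $W$ and a different conjugate $W'$. Since $\Omega\cap W\subseteq W'$, we obtain a polynomial $Q_W$ cutting $W$ with
\begin{equation}\label{eq:conjugate}
\mu_y(Q_W)\ge\frac1{2n^2D(W)}\qquad\text{for all }y\in\Omega\cap W.
\end{equation}
For all other $W$, take $Q_W=1$. Now set
$$
\Theta=\sum_{l=1}^{n-1}\frac1{r_l(\xi)}\left(2\Big(r_{l+1}(\xi)-\frac{2n}{D(Z_l)}\Big)_++\frac{4n\cdot\one\{Z_l\text{ is not invariant}\}}{D(Z_l)}\right).
$$
By \eqref{eq:gap}, \eqref{eq:conjugate} and Theorem \ref{thm:model}, $\EE\Theta$ is bounded in terms of $n$. If $r_{l+1}(\xi)>\Theta\,r_l(\xi)$, the first term in the parentheses forces $r_{l+1}(\xi)<4n/D(Z_l)$, which gives the degree bound. The second term then forces $Z_l$ to be invariant.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first prove a refinement of part (1), and then deduce the other two parts from it. From now on $d=d_1+\cdots+d_k$, and $C_1,C_2$ denote constants depending only on $M$.

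\subsection{The upper bound}
Let $\xi_i\in X_i(\FF)$ be independent, and put $\xi=(\xi_1,\ldots,\xi_k)$. Apply the construction of Section \ref{sec:model} to each $\xi_i$, making the random choices independently for different $i$. Write $r^i_l$ for the scales of $\xi_i$ evaluated at $\xi_i$, and $Z^i_l$ for its random subvarieties. For $\lb=(l_1,\ldots,l_k)$ with $0\le l_i\le d_i$, put
$$
Z_\lb=Z^1_{l_1}\times\cdots\times Z^k_{l_k},\qquad\rho_\lb=\max_ir^i_{l_i}.
$$
Theorem \ref{thm:model} passes to products. The argument follows the proof of the Schwartz-Zippel lemma with multiplicities \cite{DKSS}.

\begin{lemma}\label{lemma:product}
For every $\lb\ne0$ and every cutting rule $Q$ on $\KK^d$,
$$
\EE\,\frac{\mu_\xi(Q_{Z_\lb})}{\rho_\lb}\le2\sum_{i=1}^kd_i!.
$$
\end{lemma}

\begin{proof}
Let $W=W_1\times\cdots\times W_k$ be a value of $Z_\lb$, and let $y\in W$. Put
$$
U_i=W_1\times\cdots\times W_i\times\{y_{i+1}\}\times\cdots\times\{y_k\},\qquad e_i=\mult_{U_i}Q_W.
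$$
Then $e_0=\mult_yQ_W$ and $e_k=0$, and $e_{i-1}=e_i$ if $l_i=0$. If $l_i\ge1$, choose $\beta$ with $|\beta|=e_i$ and points $w_a\in W_a$, $a<i$, such that
$$
Q^i(z)=(\partial^\beta Q_W)(w_1,\ldots,w_{i-1},z,y_{i+1},\ldots,y_k)
$$
cuts $W_i$. We make this choice as a function of $W$ and $y_{i+1},\ldots,y_k$ only. The point obtained by setting $z=y_i$ lies in $U_{i-1}$, so $\mult_{y_i}Q^i\ge e_{i-1}-e_i$. Since $\deg Q^i\le\deg Q_W$, summing over $i$ gives
$$
\mu_y(Q_W)\le\sum_{i\,:\,l_i\ge1}\mu_{y_i}(Q^i).
$$
Condition on the points and subvarieties of all sources other than the $i$-th. This does not change the law of $(\xi_i,Z^i_{l_i})$, and it makes $W_i\mapsto Q^i$ a cutting rule. Theorem \ref{thm:model} now gives $\EE[\mu_{\xi_i}(Q^i)/r^i_{l_i}]\le2\,d_i!$. The lemma follows, since $\rho_\lb\ge r^i_{l_i}$.
\end{proof}

For $\Delta\ge1$, let $\alpha(\Delta)$ be the maximum of $\delta(Z)$ over the admissible $Z$ whose factors have degree at most $\Delta$. This is a non-decreasing function, and $0\le\alpha(\Delta)\le\alpha$.

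\begin{theorem}\label{thm:upper}
Suppose that all coordinates of $\xi$ lie in a set $S\subseteq\FF$ with $q$ elements. Then
$$
\sum_{i=1}^kc_iH(\xi_i)-\sum_{j=1}^mp_jH(\pi_j(\xi))\le\int_{1/q}^1\alpha\big((4d/t)^d\big)\,\frac{dt}t+C_1.
$$
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:scales} to each $\pi_j(\xi)$. Write $\sigma^j_1\le\cdots\le\sigma^j_{n_j}$ for its scales evaluated at $\pi_j(\xi)$, put $\sigma^j_0=0$, and let $P^j$ be its cutting rule. Put $X=X_1\times\cdots\times X_k$. We use the following cutting rules on irreducible varieties $W\subseteq\KK^d$ of positive dimension, taking $Q_W=1$ whenever a rule does not apply.
\begin{itemize}
\item If $e=\dim\pi_j(W)\ge1$, take $Q_W=P^j_{\overline{\pi_j(W)}}\circ\pi_j$. Then $\mu_\xi(Q_W)\ge\sigma^j_e/M$ when $\xi\in W$.
\item If $W\not\subseteq X$, take an equation of $X$ that cuts $W$. Then $\mu_\xi(Q_W)\ge1/M$.
\item Take a coordinate $z$ that is not constant on $W$, and let $Q_W=\prod_{s\in S}(z-s)$. Then $\mu_\xi(Q_W)\ge1/q$.
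\end{itemize}
By Lemma \ref{lemma:product}, each of the random variables
\begin{equation}\label{eq:ratios}
\frac{\sigma^j_{\dim\pi_j(Z_\lb)}}{\rho_\lb},\qquad\frac{\one\{Z_\lb\not\subseteq X\}}{\rho_\lb},\qquad\frac1{q\rho_\lb}\qquad(\lb\ne0,\ j\in[m])
\end{equation}
has expectation bounded in terms of $M$. Let $\Theta$ be the maximum of $1$, the variables \eqref{eq:ratios}, and the variables that Proposition \ref{prop:gap} attaches to $\xi_1,\ldots,\xi_k$. Then $\EE\Theta\le C_2$.

Fix an outcome of all the random variables. For $0<t\le1$, put
$$
l_i(t)=\#\{l\in[d_i]\mid r^i_l<t\},\qquad Z(t)=Z_{\lb(t)}.
$$
Since $\rho_{\lb(t)}<t$, the definition of $\Theta$ gives:
\begin{enumerate}[(i)]
\item $\dim\pi_j(Z(t))\le\#\{l\in[n_j]\mid\sigma^j_l<\Theta t\}$;
\item $Z(t)\subseteq X$ if $t\le1/\Theta$;
\item $\lb(t)=0$ if $t\le1/(q\Theta)$.
\end{enumerate}

Call $t$ \emph{exceptional} if $t>1/\Theta$, or $1/(q\Theta)<t<1/q$, or $r^i_l<t\le\Theta r^i_l$ for some $i$ and some $1\le l<d_i$. The exceptional set has measure at most $(d+1)\log\Theta$ with respect to $dt/t$.

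Let $t\ge1/q$ be non-exceptional. If $l=l_i(t)$ satisfies $1\le l<d_i$, then $r^i_{l+1}\ge t>\Theta r^i_l$. By Proposition \ref{prop:gap}, the $i$-th factor of $Z(t)$ is invariant and has degree at most $(4d/t)^d$. This is also true if $l=0$ or $l=d_i$. Together with (ii), it shows that $Z(t)$ is admissible. By (i),
$$
\sum_ic_i\,l_i(t)\le\alpha\big((4d/t)^d\big)+\sum_jp_j\,\#\{l\in[n_j]\mid\sigma^j_l<\Theta t\}.
$$
The left-hand side is at most $d$ for exceptional $t$. By (iii), it is zero for non-exceptional $t<1/q$. We integrate against $dt/t$, using
$$
\int_0^1l_i(t)\,\frac{dt}t=\sum_{l=1}^{d_i}\log\frac1{r^i_l},\qquad\int_0^{1/\Theta}\#\{l\in[n_j]\mid\sigma^j_l<\Theta t\}\,\frac{dt}t=\sum_{l=1}^{n_j}\log\frac1{\sigma^j_l}.
$$
This gives
$$
\sum_ic_i\sum_{l=1}^{d_i}\log\frac1{r^i_l}\le\sum_jp_j\sum_{l=1}^{n_j}\log\frac1{\sigma^j_l}+\int_{1/q}^1\alpha\big((4d/t)^d\big)\frac{dt}t+d(d+1)\log\Theta.
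$$
To finish, take expectations, and apply \eqref{eq:entropy} and the bound $\EE\log\Theta\le\log C_2$.
\end{proof}

\subsection{Subvarieties of bounded degree}
An admissible variety of large degree may have few points over $\FF_q$, so the lower bound in Theorem \ref{thm:main} requires a bound on degrees. We obtain one by applying Theorem \ref{thm:upper} over large extensions. Recall the Lang-Weil estimate \cite{LW}: a geometrically irreducible variety $W\subseteq\KK^n$ over $\FF_q$ has $(1+O(q^{-1/2}))q^{\dim W}$ rational points, where the implied constant depends only on $n$ and $\deg W$.

The \emph{dimension vector} of an admissible $Z$ is the list of the numbers $\dim Z_i$ and $\dim\pi_j(Z)$. It determines $\delta(Z)$. Only finitely many dimension vectors are possible for a given $M$.

\begin{prop}\label{prop:degree}
There is an integer $\Delta$, depending only on $M$, such that $\alpha(\Delta)=\alpha$ for all weights whenever $\FF$ is an infinite algebraic extension of a finite field.
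\end{prop}

\begin{proof}
First fix the weights, and choose an admissible $Z$ with $\delta(Z)=\alpha$. Let $\FF_q$ run over arbitrarily large finite subfields of $\FF$ over which the datum and $Z$ are defined. Let $\xi_i$ be uniform on $Z_i(\FF_q)$. The varieties $Z_i$ and $\overline{\pi_j(Z)}$ are fixed and geometrically irreducible, so the Lang-Weil estimate gives
$$
\sum_ic_iH(\xi_i)-\sum_jp_jH(\pi_j(\xi))\ge\alpha\log q-o(1).
$$
Apply Theorem \ref{thm:upper} over $\FF$ and let $q\to\infty$. We get
$$
\int_0^1\Big(\alpha-\alpha\big((4d/t)^d\big)\Big)\frac{dt}t\le C_1.
$$
Choose $\gamma>0$, depending only on $M$ and the weights, such that distinct values of $\delta$ on possible dimension vectors differ by at least $\gamma$. If $\alpha(\Delta)<\alpha$, the integrand is at least $\gamma$ for $t\ge4d\Delta^{-1/d}$. Hence $\Delta\le(4d\,e^{C_1/\gamma})^d$. This proves the result with $\Delta$ depending on the weights.

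To remove that dependence, consider the pairs $(v,\mathcal V)$, where $v$ is a possible dimension vector and $\mathcal V$ is a set of such vectors, for which some weights give $\delta(v)>\max_{\mathcal V}\delta$. There are finitely many pairs. Fix such weights for each pair, and take a $\Delta$ that works for all the weights so fixed. Suppose that $\alpha(\Delta)<\alpha$ for some datum and some weights. Let $v$ be the dimension vector of a maximizer, and let $\mathcal V$ consist of the dimension vectors realized in degree at most $\Delta$. Then $\alpha(\Delta)<\alpha$ also for the weights fixed for $(v,\mathcal V)$, a contradiction.
\end{proof}

An irreducible variety of degree at most $\Delta$ is the zero set of the polynomials of degree at most $\Delta$ that vanish on it. If the variety is defined over a perfect field, this space of polynomials has a basis over that field. Also, inclusion, geometric irreducibility, degree, dimension, and the dimension of an image are constructible conditions in families over $\ZZ$.

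For a dimension vector $v$, we may therefore form the constructible set $\mathcal T_v$ of systems of equations of degree at most $\Delta$, of a fixed sufficient length, which define irreducible subvarieties $Z_i\subseteq X_i$ of degree at most $\Delta$ with dimension vector $v$. These sets form a constructible family over $\ZZ$, parametrized by the coefficients of the datum. In particular, the number and the degrees of the polynomials describing $\mathcal T_v$ are bounded in terms of $M$.

\begin{lemma}\label{lemma:descent}
There is an integer $q_0$, depending only on $M$, with the following property. Suppose that the datum is defined over $\FF_q$ with $q\ge q_0$, and that $e$ is a power of a prime larger than $q_0$. If $\mathcal T_v$ has a point over $\FF_{q^e}$, then it has a point over $\FF_q$.
\end{lemma}

\begin{proof}
We prove this for any constructible set $\mathcal T$ over $\FF_q$ of bounded complexity, by induction on its dimension. Let $x\in\mathcal T(\FF_{q^e})$, and let $Y$ be a geometric component of $\overline{\mathcal T}$ containing $x$.

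Suppose that $Y$ is stable under the Frobenius map $\varphi$ of $\FF_q$. The set $Y\setminus\mathcal T$ lies in a proper closed subset of $Y$ of bounded complexity. So the Lang-Weil estimate gives a point of $\mathcal T(\FF_q)$ when $q$ is large.

Otherwise, the orbit of $Y$ under $\varphi$ has bounded length greater than one. For large $q_0$ this length does not divide $e$. Then $x$ lies on the two distinct components $Y$ and $\varphi^e(Y)$. Intersect $\mathcal T$ with the union of the pairwise intersections of the components of $\overline{\mathcal T}$. The resulting set contains $x$, is defined over $\FF_q$, and has bounded complexity and smaller dimension. The induction hypothesis applies to it.
\end{proof}

We can now complete the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Theorem \ref{thm:upper}, since $\alpha(\cdot)\le\alpha$.

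For part (3), first let $\FF=\FF_q$ with $q\ge q_0$. Choose a prime $\ell>q_0$, and let $\FF'$ be the union of the fields $\FF_{q^e}$, where $e$ runs over the powers of $\ell$. A variety that is admissible over $\FF$ is admissible over $\FF'$. By Proposition \ref{prop:degree}, there is a vector $v$ with $\delta(v)\ge\alpha$ such that $\mathcal T_v$ has a point over $\FF'$. By Lemma \ref{lemma:descent}, it has a point over $\FF_q$. Thus $\alpha(\Delta)=\alpha$.

Next, let $\FF$ be algebraically closed, and let $Z$ be a maximizer. Choose a finitely generated subring $R\subseteq\FF$ over which the datum and $Z$ are defined. Let $\Sigma\subseteq\operatorname{Spec}R$ be the set of points at which $\mathcal T_v$ is geometrically non-empty for some $v$ with $\delta(v)\ge\alpha$. This set is constructible. At each closed point of a dense open subset, $Z$ specializes to an admissible variety with the same dimension vector, over the algebraic closure of a finite field. By Proposition \ref{prop:degree}, all these closed points belong to $\Sigma$. They are dense, so $\Sigma$ contains the generic point. Again $\alpha(\Delta)=\alpha$.

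The upper bound in (2) is part (1). For the lower bound, we may assume that $q$ is large in terms of $M$, since $\bl_{\FF_q}\ge1$ and $\alpha\le M$. Take a maximizer $Z$ whose factors have degree at most $\Delta$. The varieties $\overline{\pi_j(Z)}$ then have bounded degree as well. If $\xi_i$ is uniform on $Z_i(\FF_q)$, the Lang-Weil estimate gives
$$
H(\xi_i)\ge\dim Z_i\cdot\log q-1,\qquad H(\pi_j(\xi))\le\dim\pi_j(Z)\cdot\log q+1.
$$
Hence $\log\bl_{\FF_q}(\pi,\cc,\tup)\ge\alpha\log q-k-m$.
\end{proof}

\subsection{Consequences and examples}
Let $k=1$ and $c_1=1$. We recall why \eqref{eq:BL} is the best constant in \eqref{eq:functional}; this is the duality of \cite{CCE}. Put $g=\prod_j(f_j\circ\pi_j)^{p_j}$. If the law of $\xi$ is proportional to $g$ on a finite set $E$, then
$$
\log\sum_Eg=H(\xi)+\sum_jp_j\,\EE\log f_j(\pi_j(\xi))\le H(\xi)+\sum_jp_j\Big(\log\sum f_j-H(\pi_j(\xi))\Big).
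$$
Conversely, given $\xi$, let $f_j$ be the law of $\pi_j(\xi)$. Then
$$
H(\xi)-\sum_jp_jH(\pi_j(\xi))=H(\xi)+\EE\log g(\xi)\le\log\sum_{X(\FF)}g.
$$

\begin{proof}[Proof of Corollary \ref{coro:slavov}]
The hypothesis gives $\alpha=0$, so Theorem \ref{thm:main}(1) yields \eqref{eq:functional}. For the last statement, let $f_j$ be the indicator function of $\pi_j(E)$.
\end{proof}

In \cite{Sla}, the complexity of a morphism is measured by its graph. That case reduces to ours on replacing $X$ by the graph of $(\pi_1,\ldots,\pi_m)$.

\begin{proof}[Proof of Corollary \ref{coro:averages}]
Take $\tup=(1/r,1-1/s)$. We have
$$
\langle A_Vf,g\rangle=\frac1{q^n|V(\FF_q)|}\sum_{(x,y)\in X(\FF_q)}f(x)g(y).
$$
By \eqref{eq:functional} and duality,
$$
\|A_V\|_{L^r\to L^s}=\bl_{\FF_q}(\pi,1,\tup)\cdot\frac{q^{np_1+np_2}}{q^n|V(\FF_q)|}.
$$
The denominator is $\asymp q^{\dim X}$ by the Lang-Weil estimate. Theorem \ref{thm:main}(2) now gives the exponent $\alpha+np_1+np_2-\dim X=\beta$.
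\end{proof}

\begin{example}\label{ex:contact}
Let $\FF$ have characteristic different from $2$. For $a\in\{-1,0,1\}$, define a map on $X=\KK^3$ by
$$
\pi_a(x,y,z)=\big(y-ax,\ z-xy+\tfrac12ax^2\big).
$$
Its fibers are smooth irreducible curves tangent to $T_a=\partial_x+a\partial_y+y\partial_z$. Take all three exponents equal to $1/2$. At every point the vectors $T_a$ span a plane, which each $d\pi_a$ maps onto a line. Since $2>3/2$, the dimension condition for the differentials fails everywhere.

The condition for subvarieties holds. It is an equality for points and for $X$. A curve is contracted by at most one $\pi_a$. If a surface has a one-dimensional image under $\pi_a$, it is tangent to $T_a$. This happens for at most one $a$, because $T_a$, $T_b$ and $[T_a,T_b]=(a-b)\partial_z$ are independent for $a\ne b$. Corollary \ref{coro:slavov} therefore gives
$$
|E|^2\le C\,|\pi_{-1}(E)|\,|\pi_0(E)|\,|\pi_1(E)|\qquad\text{for every finite }E\subseteq\FF^3,
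$$
with an absolute constant $C$.
\end{example}

\begin{example}\label{ex:flags}
For flag varieties the exponent has a closed form. Let $\mathbf G$ be a split semisimple group over $\ZZ$, with Borel subgroup $\mathbf B$ and Weyl group $\mathcal W$. Let $\mathbf P_1,\ldots,\mathbf P_m\supseteq\mathbf B$ be parabolic subgroups, with Weyl groups $\mathcal W_j$. Write $\ell(w)$ for the length of $w\in\mathcal W$, and $\ell_j(w)$ for the least length in $w\mathcal W_j$. Then the best constant in \eqref{eq:functional} for the projections $\pi_j:\mathbf G/\mathbf B\to\mathbf G/\mathbf P_j$ over $\FF_q$ is
$$
\asymp q^{\alpha},\qquad\alpha=\max_{w\in\mathcal W}\Big(\ell(w)-\sum_{j=1}^mp_j\ell_j(w)\Big),
$$
with implied constants depending only on $\mathbf G$ and $m$.

The lower bound comes from the Schubert cells. For the upper bound, cover $\mathbf G/\mathbf B$ by finitely many affine charts over $\ZZ$, each mapped into an affine chart by every $\pi_j$, and apply Theorem \ref{thm:main} to each chart. It remains to compare an irreducible $Z\subseteq\mathbf G/\mathbf B$ with a Schubert variety. Let $L$ be ample on $\mathbf G/\mathbf B$, and let $L_j$ be the pullback of an ample class on $\mathbf G/\mathbf P_j$. The numbers $L_j^e\cdot L^{\dim Z-e}\cdot[Z]$ are non-negative, and they are positive exactly when $e\le\dim\pi_j(Z)$. The class $[Z]$ is a non-negative combination of Schubert classes \cite{FMSS}. Any $w$ occurring in this combination therefore satisfies $\ell(w)=\dim Z$ and $\ell_j(w)\le\dim\pi_j(Z)$ for all $j$.
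\end{example}

\begin{thebibliography}{BBBCF20}

\bibitem[AI20]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020), 107045.

\bibitem[AJN22]{AJN} V. Anantharam, V. Jog, and C. Nair, \emph{Unifying the Brascamp-Lieb inequality and the entropy power inequality}, IEEE Trans. Inform. Theory \textbf{68} (2022), 7665--7684.

\bibitem[BBBCF20]{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. G. Cowling, and T. C. Flock, \emph{On the nonlinear Brascamp-Lieb inequality}, Duke Math. J. \textbf{169} (2020), 3291--3338.

\bibitem[BCCT08]{BCCT} J. Bennett, A. Carbery, M. Christ, and T. Tao, \emph{The Brascamp-Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.

\bibitem[BCCT10]{BCCT2} J. Bennett, A. Carbery, M. Christ, and T. Tao, \emph{Finite bounds for H\"older-Brascamp-Lieb multilinear inequalities}, Math. Res. Lett. \textbf{17} (2010), 647--666.

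\bibitem[CSW08]{CSW} A. Carbery, B. Stones, and J. Wright, \emph{Averages in vector spaces over finite fields}, Math. Proc. Cambridge Philos. Soc. \textbf{144} (2008), 13--27.

\bibitem[CCE09]{CCE} E. A. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp-Lieb type inequalities}, Geom. Funct. Anal. \textbf{19} (2009), 373--405.

\bibitem[Cha89]{Cha} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989), 305--318.

\bibitem[CP99]{CP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. \textbf{8} (1999), 471--481.

\bibitem[CD26]{CD} C. Chindris and H. Derksen, \emph{Algebraicity of the Brascamp-Lieb constants}, arXiv:2603.09057.

\bibitem[Chr11]{Chr} M. Christ, \emph{Quasiextremals for a Radon-like transform}, arXiv:1106.0722.

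\bibitem[CDKSY15]{CDKSY} M. Christ, J. Demmel, N. Knight, T. Scanlon, and K. Yelick, \emph{On H\"older-Brascamp-Lieb inequalities for torsion-free discrete Abelian groups}, arXiv:1510.04190.

\bibitem[DKSS13]{DKSS} Z. Dvir, S. Kopparty, S. Saraf, and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013), 2305--2328.

\bibitem[EKL95]{EKL} L. Ein, O. K\"uchle, and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[ELS01]{ELS} L. Ein, R. Lazarsfeld, and K. E. Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. \textbf{144} (2001), 241--252.

\bibitem[FMSS95]{FMSS} W. Fulton, R. MacPherson, F. Sottile, and B. Sturmfels, \emph{Intersection theory on spherical varieties}, J. Algebraic Geom. \textbf{4} (1995), 181--193.

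\bibitem[HH02]{HH} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002), 349--369.

\bibitem[Joh26]{Joh} B. Johnsrude, \emph{Discrete nonlinear H\"older-Brascamp-Lieb inequalities: a local approach}, arXiv:2607.21864.

\bibitem[KS13]{KS} D. Koh and C.-Y. Shen, \emph{Extension and averaging operators for finite fields}, Proc. Edinb. Math. Soc. \textbf{56} (2013), 599--614.

\bibitem[LW54]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[Mat86]{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[Nak05]{Nak} M. Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. \textbf{357} (2005), 3285--3297.

\bibitem[SS75]{SS} G. Scheja and U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. \textbf{278/279} (1975), 174--190.

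\bibitem[Sla26]{Sla} K. Slavov, \emph{Sharp bounds for frame counts and setwise stabilizers in classical groups}, arXiv:2608.11863.

\bibitem[TYZ22]{TYZ} J. Tidor, H.-H. H. Yu, and Y. Zhao, \emph{Joints of varieties}, Geom. Funct. Anal. \textbf{32} (2022), 302--339.

\bibitem[Wal20]{Wal} M. N. Walsh, \emph{The polynomial method over varieties}, Invent. Math. \textbf{222} (2020), 469--512.

\bibitem[YZ23]{YZ} H.-H. H. Yu and Y. Zhao, \emph{Joints tightened}, Amer. J. Math. \textbf{145} (2023), 569--583.

\end{thebibliography}

\end{document}
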